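\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{letteredtheorem}{Theorem}
\renewcommand{\theletteredtheorem}{\Alph{letteredtheorem}}
\newtheorem{letteredcorollary}[letteredtheorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
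\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}

\title{Koll\'ar's conjecture via positivity along the diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Koll\'ar's conjecture in every dimension: a smooth complex projective
variety \(M^n\) with generically large fundamental group satisfies
\[
        \chi(M,K_M)\geq 0 .
\]
More precisely, its universal cover \(X\) has no nonzero \(L^2\) holomorphic
\(p\)-forms for \(p<n\). If the fundamental group is large, then the whole
reduced \(L^2\)-cohomology of \(X\) lies in degree \(n\), and hence
\((-1)^n\chi(M)\geq0\). The group need not be linear or residually finite, and
no K\"ahler form is required to have exact lift.

The proof takes place on \((X\times X)/\pi_1(M)\). It combines a count of
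\(L^2\)-sections vanishing along the diagonal with an adiabatic form of the
Hodge--Riemann relations.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:introduction}

Gromov discovered that a large fundamental group can force the
\(L^2\)-cohomology of a K\"ahler manifold into a single degree
\cite{Gromov1991}. If the K\"ahler form of a closed manifold of complex
dimension \(n\) has a bounded primitive on the universal cover, then every
\(L^2\)-harmonic form of degree different from \(n\) on that cover is zero.
Atiyah's \(L^2\)-index theorem \cite{Atiyah} turns this vanishing into sign
conditions on characteristic numbers. Cao--Xavier \cite{CaoXavier} and
Jost--Zuo \cite{JostZuo} extended the argument to primitives of linear growth.
In scalar curvature geometry, Bei and Cecchini \cite{BeiCecchini} recently drew
sharp conclusions from Gromov's two-form method with no growth condition on the
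primitive at all.

In the present paper we remove the primitive itself from the vanishing theorem
for projective manifolds. A K\"ahler form with exact lift prevents the cover
from containing compact subvarieties of positive dimension. We show that this
consequence already implies the vanishing. For holomorphic forms it is enough
that no such subvariety passes through a very general point. This is the
setting of a conjecture made by Koll\'ar in 1995
\cite[Conjecture~18.12.1]{Kollar1995}: a smooth projective variety with
generically large fundamental group satisfies \(\chi(M,K_M)\geq0\).

Our arguments apply to every Galois cover, so we state Koll\'ar's notions in
that generality. Throughout the paper, varieties and covers are connected, and
dimensions are complex dimensions.

\begin{definition}
\label{def:large}
Let \(M\) be a smooth complex projective variety, and let \(\pi:X\to M\) be a
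Galois cover. A point of \(X\) is called free if it lies on no compact
irreducible analytic subset of positive dimension. The cover is large if every
point is free. It is generically large if the non-free points project into a
countable union of proper algebraic subsets of \(M\).
\end{definition}

Let \(\Gamma\) be the deck group and let \(Z\subset M\) be an irreducible
subvariety. The irreducible components of \(\pi^{-1}(Z)\) are compact exactly
when the fundamental group of the normalization of \(Z\) has finite image in
\(\Gamma\). Thus \(M\) has large, or generically large, fundamental group in
the sense of \cite{Kollar1995} exactly when its universal cover has the
corresponding property.

We write \(\cH^{k}_{(2)}(X)\) and \(\cH^{p,q}_{(2)}(X)\) for the spaces of
\(L^2\)-harmonic forms with respect to a K\"ahler metric lifted from \(M\). In
particular, \(\cH^{p,0}_{(2)}(X)\) is the space of \(L^2\) holomorphic
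\(p\)-forms. Our first theorem settles Koll\'ar's conjecture.

\begin{letteredtheorem}
\label{thm:kollar}
Let \(M\) be a smooth complex projective variety of dimension \(n\geq1\), and
let \(X\to M\) be a generically large Galois cover with deck group \(\Gamma\).
Then
\[
        \cH^{p,0}_{(2)}(X)=0\qquad\text{for every }p<n,
\]
and consequently
\[
        \chi(M,K_M)=\dim_\Gamma\cH^{n,0}_{(2)}(X)\geq0 .
\]
In particular, \(\chi(M,K_M)\geq0\) whenever \(M\) has generically large
fundamental group.
\end{letteredtheorem}

When every point is free, the same method reaches all Hodge types.

\begin{letteredtheorem}
\label{thm:large}
Let \(M\) be a smooth complex projective variety of dimension \(n\geq1\), and
let \(X\to M\) be a large Galois cover. Then
\[
        \cH^{k}_{(2)}(X)=0\qquad\text{for every }k\neq n .
\]
Consequently,
\[
        (-1)^{n-p}\chi(M,\Omega^p_M)\geq0\quad(0\leq p\leq n),
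        \qquad
        (-1)^n\chi(M)\geq0 .
\]
\end{letteredtheorem}

\begin{remark}
Koll\'ar's inequality for varieties of maximal Albanese dimension follows from
the generic vanishing theorem of Green--Lazarsfeld \cite{GreenLazarsfeld}.
Deng--Wang \cite{DengWangKollar} proved the inequality, together with the
vanishing in Theorem~\ref{thm:kollar} for the universal cover, when
\(\pi_1(M)\) has a complex linear representation with finite kernel. See
\cite{DengSurvey} for a survey. Their proof uses techniques from the linear
Shafarevich conjecture, which require a representation. For general groups one
cannot appeal to holomorphic convexity instead: the recent preprint
\cite{OpenAIFourfold} constructs a projective fourfold with large fundamental
group whose universal cover is not Stein.
\end{remark}

\begin{remark}
Aspherical projective manifolds have large fundamental group
\cite[Proposition~6.7]{LiuMaximWang}. For them, Theorem~\ref{thm:large} gives
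the Singer conjecture, the Hopf sign conjecture, and the Hodge-theoretic
refinement proposed by Arapura--Maxim--Wang \cite{ArapuraMaximWang}. The
expectation that largeness alone governs the sign of \(\chi(M)\) comes from
\cite{LiuMaximWang,ArapuraWang}. Deng--Wang \cite{DengWangHopf} established
that sign in the presence of a large linear representation. They proved more
generally that every perverse sheaf then has nonnegative Euler characteristic,
a statement which we do not address here. Di Cerbo--Lombardi
\cite{DiCerboLombardi} obtained the \(L^2\)-vanishing for varieties with
semismall Albanese map and residually finite fundamental group.
\end{remark}

Theorem~\ref{thm:kollar} has a consequence for an arbitrary Galois cover
\(X\to M\). Campana \cite{Campana} and Koll\'ar \cite{Kollar1993} constructed a
dominant rational map \(M\dashrightarrow\operatorname{Sh}_X(M)\), the
Shafarevich map, with the following property. An irreducible subvariety \(Z\)
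through a very general point of \(M\) is contracted to a point if and only if
the irreducible components of \(\pi^{-1}(Z)\) are compact.

\begin{letteredcorollary}
\label{cor:shafarevich}
Let \(X\) be a Galois cover of a smooth complex projective variety \(M\). If
\(X\) carries a nonzero \(L^2\) holomorphic \(p\)-form, then
\[
        \dim\operatorname{Sh}_X(M)\leq p .
\]
\end{letteredcorollary}

The case \(p=1\) goes back to Gromov \cite{Gromov1989}. For the maximal free
abelian cover, the corollary is the \(L^2\) form of the Green--Lazarsfeld
theorem.

\begin{example}
The following covers show the role of the hypotheses.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Let \(M=C\times\PP^1\), where \(C\) is a curve of genus \(g\geq2\). Then
\(\chi(M,K_M)=1-g<0\), so an infinite fundamental group is not enough in
Theorem~\ref{thm:kollar}. The universal cover gives equality in
Corollary~\ref{cor:shafarevich} with \(p=1\).
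\item The blow-up of an abelian threefold at a point has generically large
fundamental group and \(\chi(M)=2\). Hence generic largeness is not enough in
Theorem~\ref{thm:large}.
\item An infinite cyclic cover of a simple abelian variety of dimension at
least two is large, although no K\"ahler form has exact lift to it.
\end{enumerate}
\end{example}

The analytic core of both theorems is an inequality on complete K\"ahler
manifolds, in which neither the group nor the cover appears. Square brackets
denote classes in reduced \(L^2\)-cohomology.

\begin{letteredtheorem}
\label{thm:adiabatic}
Let \(1\leq m<n\), and put \(N=m+n\) and \(r=n-m\). Let \((Y,\Omega)\) be a
connected complete K\"ahler manifold of dimension \(N\) and infinite volume.
Suppose that we are given the following smooth closed forms on \(Y\):
\begin{itemize}
\item a bounded semipositive \((1,1)\)-form \(\beta\) with \(\beta^{m+1}=0\);
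\item a compactly supported real \((1,1)\)-form \(e\);
\item an \(L^2\)-form \(u\) of type \((m,m)\).
\end{itemize}
Assume that
\begin{equation}
\label{eq:adiabatic-hypothesis}
        u\wedge\beta=0,
        \qquad
        [u\wedge\Omega^{r+1}]=-[\beta^m\wedge e\wedge\Omega^r],
\end{equation}
and set
\[
        \varepsilon:=\Bigl|\int_Y u\wedge\bar u\wedge\Omega^r\Bigr|,
        \qquad
        Q:=\max_{0\leq j\leq m}
        \Bigl|\int_Y e^2\wedge\beta^j\wedge\Omega^{N-2-j}\Bigr| .
\]
Then, for every \(t\geq1\),
\begin{equation}
\label{eq:adiabatic}
        \Bigl|\int_Y u\wedge e\wedge\Omega^{n-1}\Bigr|^2
        \leq
        C_N\,Q\Bigl(t^{m-1}\varepsilon+\frac Qt\Bigr),
\end{equation}
where \(C_N\) depends only on \(N\).
\end{letteredtheorem}

We now explain how this inequality is used. The manifold
\(W=(X\times X)/\Gamma\) is an infinite cover of \(M\times M\), and it contains
a compact diagonal \(\Delta\cong M\). Let \(\omega_1\) and \(\omega_2\) be the
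K\"ahler forms coming from the two factors. If \(X\) has primitive
\(L^2\)-harmonic forms of degree \(m<n\), their reproducing kernel is a closed
\(L^2\)-form \(u\) on \(W\). After restricting the first variable to an
\(m\)-dimensional subvariety, \(u\) has a nonzero period on the diagonal. On
the other hand, its Hodge--Riemann square for the form
\(A\omega_1+k^{-1}\omega_2\) is of order \(k^{m-n}\), which tends to zero as
\(k\to\infty\).

These two facts conflict if \(A\omega_1+k^{-1}\omega_2\) remains uniformly
positive along the diagonal. We prove such positivity over a Zariski open
subset of the first factor, with \(A\) independent of \(k\)
(Theorem~\ref{thm:base-locus}). Largeness enters through the separation of
arbitrary jets at free points. For earlier results on the local positivity
created by a large fundamental group, see
\cite{Kollar1993,Takayama,DiCerboDiCerbo}. Counting the conditions that a
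compact subvariety imposes on \(L^2\)-sections is an idea of
Napier--Ramachandran \cite{NapierRamachandran}. Differentiating sections in a
parameter direction is the method of Ein--K\"uchle--Lazarsfeld \cite{EKL}.

Over the remaining points of the first factor there may be a base locus which
depends on \(k\), and we have no control of its geometry.
Theorem~\ref{thm:adiabatic} is designed for this situation, since it involves
only intersection numbers. For \(m=1\) it is an instance of the Hodge index
theorem, and its use here resembles the classical argument on the square of a
curve \cite{Grothendieck}. For \(m>1\) the class of \(u\) need not be
primitive. We control the error by stretching the metric to \(\Omega+t\beta\).

Section~\ref{sec:preliminaries} recalls the facts we need about
\(L^2\)-cohomology and \(L^2\)-sections. Positivity along the diagonal is
proved in Section~\ref{sec:diagonal}, and Theorem~\ref{thm:adiabatic} in
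Section~\ref{sec:adiabatic}. These two sections are independent of each other.
They are combined in Section~\ref{sec:vanishing}, which ends with the proofs of
Theorems~\ref{thm:kollar} and~\ref{thm:large} and of
Corollary~\ref{cor:shafarevich}.

\section{Hodge-theoretic and holomorphic preliminaries}
\label{sec:preliminaries}

We use the normalization \(dd^c=\frac{i}{2\pi}\partial\bar\partial\).

\subsection{Reduced \texorpdfstring{\(L^2\)}{L2}-cohomology}
\label{subsec:L2}

Let \((Y,\Theta)\) be a connected complete K\"ahler manifold. For a smooth
closed \(L^2\)-form \(w\), we denote by \([w]\) its class modulo the
\(L^2\)-closure of the differentials of compactly supported smooth forms. This
class is unchanged when \(\Theta\) is replaced by a uniformly equivalent
metric. We use the following standard facts; see
\cite[Section~1]{Gromov1991} and \cite[Chapter~8]{Ballmann}.

\begin{enumerate}[label=\textup{(H\arabic*)}]
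\item\label{H1} Every \(L^2\)-harmonic form is closed and coclosed. The class
\([w]\) contains a unique harmonic form \(\widehat w\). It is the orthogonal
projection of \(w\) to the harmonic space, so \(\|\widehat w\|\leq\|w\|\).
\item\label{H2} The harmonic space is preserved by conjugation, by the type
decomposition, by the wedge product with \(\Theta\), and by the adjoint
operator \(\Lambda\).
\item\label{H3} The integral \(\int_Yw\wedge w'\) depends only on \([w]\) and
\([w']\). The wedge product with a bounded closed form is well defined on
classes.
\item\label{H4} If \(\gamma\) and \(d\gamma\) are bounded, then
\([d\gamma\wedge w]=0\).
\item\label{H5} If \(Y\) has infinite volume, every \(L^2\)-harmonic function
is zero.
\end{enumerate}

For a Galois cover \(X\) of a closed K\"ahler manifold \(M\) with deck group
\(\Gamma\), Atiyah's theorem \cite{Atiyah} gives
\begin{equation}
\label{eq:atiyah}
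        \chi(M,\Omega_M^p)=\sum_q(-1)^q\dim_\Gamma\cH^{p,q}_{(2)}(X).
\end{equation}

\subsection{Compact divisors}
\label{subsec:divisors}

Let \(D\) be a smooth compact connected hypersurface in a complex manifold
\(Y\). Choose a metric on \(\cO(D)\) for which the canonical section \(s_D\)
has length one outside a compact set. Its Chern form
\[
        \theta_D=\delta_D-dd^c\log|s_D|^2
\]
has compact support. Here \(\delta_D\) is the current of integration. We extend
\(\theta_D\) and \(\log|s_D|^2\) linearly to real combinations of such
hypersurfaces.

If \(w\) is a closed form on \(Y\), then \(w\wedge\theta_D\) represents the
Gysin image of \(w|_D\) in compactly supported cohomology. This has two
consequences. In top degree, \(\int_Yw\wedge\theta_D=\int_Dw\). In any degree,
if \(w\) is exact on each component of \(D\), then \(w\wedge\theta_D\) is the
differential of a compactly supported form.

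\subsection{Bergman functions and \texorpdfstring{\(L^2\)}{L2}-estimates}
\label{subsec:bergman}

Let \((Y,\Theta)\) be a Riemannian cover, not necessarily Galois, of a closed
K\"ahler manifold. Let \(\cL\) be a Hermitian holomorphic line bundle pulled
back from the base, with Chern form \(c_1(\cL)\). We write \(H^0_{(2)}(Y,\cL)\)
for the Hilbert space of \(L^2\) holomorphic sections. The Bergman function of
a closed subspace \(\cV\) with orthonormal basis \((s_j)\) is
\[
        B_\cV(y)=\sum_j|s_j(y)|^2
        =\sup\{|s(y)|^2:s\in\cV,\ \|s\|\leq1\}.
\]
By the Cauchy estimates on balls of a fixed radius, \(B_\cV\) and each of its
covariant derivatives are bounded. The same estimates show that every \(L^2\)
holomorphic section tends to zero at infinity. If \(\cV\neq0\), then
\(dd^c\log B_\cV\geq-c_1(\cL)\).

\begin{lemma}
\label{lem:finite-codimension}
Assume that \(\inf_YB_\cV>0\), and let \(\cV'\subset\cV\) be a closed subspace
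of finite codimension. Then \(B_{\cV'}\) has a positive lower bound outside a
compact set. In particular, the common zero set of \(\cV'\) is compact.
\end{lemma}

\begin{proof}
The difference \(B_\cV-B_{\cV'}\) is a finite sum of terms \(|s|^2\) with
\(s\in\cV\). It therefore tends to zero at infinity.
\end{proof}

We use the H\"ormander--Demailly estimate in the following form
\cite[Th\'eor\`eme~5.1]{Demailly1982}. Let \(\Ric(\Theta)\) be the Chern form
of \(K_Y^{-1}\), and let \(\varphi\) be a quasi-plurisubharmonic function with
\[
        c_1(\cL)+\Ric(\Theta)+dd^c\varphi\geq\tfrac14\Theta .
\]
Then for every \(\bar\partial\)-closed \(\cL\)-valued \((0,1)\)-form \(g\) with
\(\int_Y|g|^2e^{-\varphi}<\infty\), there is a section \(v\) such that
\begin{equation}
\label{eq:hormander}
        \bar\partial v=g,
        \qquad
        \int_Y|v|^2e^{-\varphi}\leq C\int_Y|g|^2e^{-\varphi},
\end{equation}
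where \(C\) is an absolute constant.

\section{Positivity along the diagonal}
\label{sec:diagonal}

In this section \(M\) is a smooth projective variety of dimension \(n\geq2\),
and \(\pi:X\to M\) is a generically large Galois cover with deck group
\(\Gamma\). Since \(X\) has a free point, it is noncompact.

For each \(x\in M\), choose coordinates \(z\) centered at \(x\) which identify
a neighborhood \(U_x\) with the ball \(\{|z|<3\}\). By compactness we may do so
with bounds that are uniform in \(x\). Fix a cutoff function \(\zeta(z)\) which
equals one for \(|z|\leq1\) and is supported in \(\{|z|<2\}\). Put
\(\varphi_x=n\zeta\log|z|^2\), extended by zero to \(M\).

Let \(L\) be a Hermitian line bundle on \(M\) whose Chern form \(\omega\) is
K\"ahler. After replacing \(L\) by a power, we may assume that \(L\) is very
ample, that \(T_M\otimes L\) and \(T_M^*\otimes L\) are globally generated, and
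that
\begin{equation}
\label{eq:choice-of-L}
        \omega+\Ric(\omega)\geq\tfrac12\omega,
        \qquad
        dd^c\varphi_x\geq-\tfrac14\omega\quad\text{for all }x\in M .
\end{equation}
We usually omit pullbacks from the notation, and we set
\(H:=H^0_{(2)}(X,L)\).

Let \(\Gamma\) act diagonally on \(X\times X\), and put
\[
        W:=(X\times X)/\Gamma,
        \qquad
        \Delta:=\{[x,x]:x\in X\}\cong M .
\]
The two projections \(\pr_1,\pr_2:W\to M\) make \(W\) a cover of
\(M\times M\). Each of them is a locally trivial bundle with fiber \(X\). We
give \(W\) the K\"ahler form \(\omega_1+\omega_2\), where
\(\omega_i=\pr_i^*\omega\). For integers \(a\geq1\) and \(j\geq0\), define
\[
        \cS(a,j):=
        \bigl\{s\in H^0_{(2)}(W,\pr_1^*L^a\otimes\pr_2^*L):
        \operatorname{ord}_\Delta s\geq j\bigr\}.
\]
Note that the power of \(L\) on the second factor is always one.

Let \(W_1\to W\) be the blow-up of \(\Delta\), with exceptional divisor
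\(E_1\). The pullbacks of the sections in \(\cS(a,j)\) generate a coherent
ideal of the form \(\mathfrak c(a,j)\cdot\cO(-jE_1)\). We call
\(\mathfrak c(a,j)\) the residual ideal.

\begin{theorem}
\label{thm:base-locus}
There is an integer \(A\geq4\) such that the following statements hold for
every \(k\geq1\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item The Bergman function of \(\cS(Ak,k)\) has a positive lower bound outside
a compact subset of \(W\).
\item The zero set of \(\mathfrak c(Ak,k)\) is compact, and its image
\(M_k\subset M\) under the first projection is a proper algebraic subset.
\end{enumerate}
\end{theorem}

\subsection{Jets at free points}

\begin{lemma}
\label{lem:jets}
We have \(\inf_XB_H>0\). Moreover, for any distinct free points
\(x_1,\dots,x_s\) and any \(j\geq1\), the evaluation map
\[
        H\longrightarrow\bigoplus_{i=1}^sL\otimes\cO_X/\mathfrak m_{x_i}^j
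\]
is surjective.
\end{lemma}

\begin{proof}
Let \(x\in X\). Lift \(\varphi_{\pi(x)}\) and \(\zeta\) to the sheet containing
\(x\), and let \(\tau\) be a holomorphic frame of \(L\) there. Apply
\eqref{eq:hormander} to \(g=\bar\partial(\zeta\tau)\) with this weight. The
solution \(v\) is holomorphic near \(x\), and it vanishes at \(x\) because
\(|z|^{-2n}\) is not integrable. Hence \(\zeta\tau-v\) is an element of \(H\)
which is nonzero at \(x\). The function \(B_H\) is thus positive. It is also
continuous and \(\Gamma\)-invariant, which proves the first statement.

Let \(H'\subset H\) consist of the sections vanishing to order at least
\(4(j+n)\) at every \(x_i\). By Lemma~\ref{lem:finite-codimension}, the zero
set of \(B_{H'}\) is a compact analytic set. Since \(x_i\) is free, it is an
isolated point of that set. The weight \(\varphi=\frac14\log B_{H'}\) is
bounded above and satisfies
\[
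        dd^c\varphi\geq-\tfrac14\omega,
        \qquad
        e^{-\varphi}\geq c\,|z|^{-2(j+n)}\quad\text{near each }x_i .
\]
Represent the prescribed jets by a smooth section \(f\) which is holomorphic
near the points \(x_i\). We may take its support in small closed balls around
these points containing no other zero of \(B_{H'}\). Then
\eqref{eq:hormander} applies to \(g=\bar\partial f\). The solution \(v\) lies
in \(L^2\) and vanishes to order at least \(j\) at each \(x_i\). Therefore
\(f-v\in H\) has the prescribed jets.
\end{proof}

\subsection{Counting conditions}

A point \(x\in X\) identifies the fiber of \(\pr_1\) over \(\pi(x)\) with
\(X\), by \(y\mapsto[x,y]\). By the mean value inequality, a section in
\(\cS(a,0)\) restricts on this fiber to an element of
\(L^a_{\pi(x)}\otimes H\cong H\).

\begin{lemma}
\label{lem:extension}
Restriction to any fiber of \(\pr_1\) maps \(\cS(1,0)\) onto \(H\). For every
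\(a\geq1\), the Bergman function of \(\cS(a,0)\) has a positive lower bound on
\(W\).
\end{lemma}

\begin{proof}
Let \(x\in M\) and \(h\in H\). Identify \(\pr_1^{-1}(U_x)\) with
\(U_x\times X\), and put \(f=\zeta\tau\otimes h\), where \(\tau\) is a
holomorphic frame of \(L\) on \(U_x\). By \eqref{eq:choice-of-L}, the estimate
\eqref{eq:hormander} applies on \(W\) to \(g=\bar\partial f\) with the weight
\(\varphi_x\circ\pr_1\). The solution \(v\) is holomorphic near the fiber over
\(x\) and vanishes on it. Thus \(f-v\) extends \(\tau(x)\otimes h\).

The frames can be chosen uniformly in \(x\), with \(|\tau(x)|=1\). Then
\(\|f-v\|\leq C\|h\|\), with \(C\) independent of \(x\). Together with
\(\inf B_H>0\), this gives the lower bound for \(a=1\). For general \(a\),
multiply by sections of \(L^{a-1}\) pulled back by \(\pr_1\).
\end{proof}

The conormal bundle of \(\Delta\) is \(T_M^*\). A section \(s\in\cS(a,j)\)
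therefore has a leading form
\[
        \sigma_j(s)\in H^0(M,\Sym^jT_M^*\otimes L^{a+1}),
\]
and the kernel of \(\sigma_j\) is \(\cS(a,j+1)\). In particular, \(\cS(a,j)\)
has finite codimension in \(\cS(a,0)\). The next lemma compares two ways of
estimating this codimension. We abbreviate \(h^0(L^i)=\dim H^0(M,L^i)\).

\begin{lemma}
\label{lem:counting}
Let \(a,k\geq1\). Suppose that the integers \(\rho,c_0,\dots,c_{2k-1}\) have
the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every point in some Zariski dense subset of \(M\), the restriction of
\(\cS(a,2k)\) to the fiber of \(\pr_1\) has codimension at least \(\rho\) in
\(H\).
\item At every point of \(M\), the leading forms \(\sigma_j(s)\) with
\(s\in\cS(a,j)\) span a space of dimension at most \(c_j\).
\end{enumerate}
Then
\[
        \rho\,h^0(L^{a-1})\leq(c_0+\dots+c_{2k-1})\,h^0(L^{a+2k}).
\]
\end{lemma}

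\begin{proof}
Let \(\nu=h^0(L^{a-1})\). In the Zariski dense set of (a), choose points
\(x_1,\dots,x_\nu\) which impose independent conditions on
\(H^0(M,L^{a-1})\). For each \(i\) there is then a section of \(L^{a-1}\) which
is nonzero at \(x_i\) and vanishes at the other chosen points. Multiplying
these sections by elements of \(\cS(1,0)\) and using
Lemma~\ref{lem:extension}, we see that restriction to the \(\nu\) fibers maps
\(\cS(a,0)\) onto \(H^{\oplus\nu}\). Hence \(\cS(a,2k)\) has codimension at
least \(\rho\nu\) in \(\cS(a,0)\).

For the upper bound, note that \(n\) general sections of \(T_M\otimes L\)
define an injective sheaf map \(T_M^*\to L^{\oplus n}\). Hence
\(\Sym^jT_M^*\otimes L^{a+1}\) is a subsheaf of a direct sum of copies of
\(L^{a+1+j}\). The subsheaf generated by the image of \(\sigma_j\) has rank at
most \(c_j\), so it projects injectively to a sum of at most \(c_j\) of these
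copies. For \(j<2k\), this gives
\[
        \dim\cS(a,j)/\cS(a,j+1)\leq c_j\,h^0(L^{a+1+j})\leq c_j\,h^0(L^{a+2k}).
\]
Summing over \(j\) proves the lemma.
\end{proof}

\subsection{The residual base locus}

We differentiate sections in the first variable. For
\(0\neq\tau\in H^0(M,L)\) and \(v\in H^0(M,T_M\otimes L)\), both regarded on
the first factor, set
\[
        \mathcal D_{\tau,v}s:=\tau^{a+1}\,v(s/\tau^a),
        \qquad s\in\cS(a,0).
\]
In local frames this is \(\tau\,v(s)-a\,s\,v(\tau)\), so it is holomorphic. It
is square integrable by the Cauchy estimates. Thus \(\mathcal D_{\tau,v}\) maps
\(\cS(a,j)\) to \(\cS(a+2,j-1)\) for \(j\geq1\). Consequently, for
\(0\leq i\leq k\),
\begin{equation}
\label{eq:differentiation}
        \tau^{2(k-i)}\,\mathcal D_{\tau,v_1}\cdots\mathcal D_{\tau,v_i}:
        \ \cS(a,k+i)\longrightarrow\cS(a+2k,k).
\end{equation}
Where \(\tau\neq0\), we may trivialize the powers of \(L\) by the powers of
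\(\tau\). Then \(\mathcal D_{\tau,v}\) becomes the derivative along the vector
field \(v/\tau\), and these vector fields span \(T_M\).

Let \(d_j\) be the dimension of the space of homogeneous polynomials of degree
\(j\) in \(n\) variables, and put
\[
        \ell_k:=d_0+\dots+d_{k-1}=\frac{k(k+1)\cdots(k+n-1)}{n!}.
\]
Then \(\ell_k\geq2^{-n}\ell_{2k}\).

\begin{proof}[Proof of Theorem~\ref{thm:base-locus}]
The ratio \(h^0(L^i)/i^n\) has a positive limit as \(i\to\infty\). We can
therefore fix \(A\geq4\) such that
\[
        h^0(L^{Ak})<(1+2^{-n})\,h^0(L^{(A-3)k})
        \qquad\text{for all }k\geq1 .
\]
Fix \(k\) and put \(a=(A-2)k\). Any positive integers \(\rho,c_j\) satisfying
the hypotheses of Lemma~\ref{lem:counting} must then obey
\begin{equation}
\label{eq:count}
        \rho<(1+2^{-n})(c_0+\dots+c_{2k-1}).
\end{equation}

Statement (i) follows from Lemmas~\ref{lem:finite-codimension}
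and~\ref{lem:extension}. It implies that the zero set of
\(\mathfrak c(Ak,k)\) is compact. Its image \(M_k\) is then algebraic, by the
theorems of Remmert and Chow. Suppose that some irreducible component \(Z\) of
this zero set maps onto \(M\). We distinguish two cases.

\smallskip
\emph{Case 1: \(Z\not\subset E_1\).}
Let \(Z_0\) be the image of \(Z\) in \(W\). It is compact and irreducible, it
is not contained in \(\Delta\), and all sections in \(\cS(Ak,k)\) vanish on it.
Choose \([x,y]\in Z_0\) with \(x\) free. The fiber of \(\pr_2|_{Z_0}\) through
this point is a compact analytic subset of \(X\) containing \(x\), so \(x\) is
isolated in it. Hence \(\pr_2|_{Z_0}\) is generically finite. Since
\(\pr_1(Z_0)=M\), we conclude that \(\dim Z_0=n\) and that both projections map
\(Z_0\) onto \(M\).

It follows that a very general point \([x,y]\in Z_0\) has two properties. The
points \(x\) and \(y\) are distinct and free. Moreover, in local product
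coordinates \((x',y')\) near \([x,y]\), the set \(Z_0\) is a graph
\(x'=g(y')\).

Let \(s\in\cS(a,2k)\). By \eqref{eq:differentiation}, all derivatives of \(s\)
of order at most \(k\) in the variable \(x'\) vanish on \(Z_0\). Taylor
expansion in \(x'-g(y')\) shows that \(s\) vanishes to order greater than \(k\)
along the graph. The restriction of \(s\) to the fiber over \(\pi(x)\) thus
vanishes to order at least \(2k\) at \(x\) and at least \(k\) at \(y\). By
Lemma~\ref{lem:jets}, these conditions are independent on \(H\). We may
therefore take
\[
        \rho=\ell_{2k}+\ell_k\geq(1+2^{-n})\ell_{2k},
        \qquad c_j=d_j .
\]
This contradicts \eqref{eq:count}.

\smallskip
\emph{Case 2: \(Z\subset E_1\).}
For every \(x\in M\) there is then a nonzero vector \(\xi\in T_xM\) at which
all the polynomials \(\sigma_k(s)_x\), \(s\in\cS(Ak,k)\), vanish.

Let \(k\leq j<2k\) and \(s\in\cS(a,j)\), and write \(\sigma=\sigma_j(s)\). Near
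the diagonal we have
\[
        s(x',y')=\sigma_{x'}(y'-x')+O(|y'-x'|^{j+1}).
\]
Differentiating \(s\) in \(x'\) along a vector field \(w\) therefore replaces
the leading form \(\sigma_x\) by the directional derivative
\(-\partial_{w(x)}\sigma_x\). Applying \eqref{eq:differentiation} with
\(i=j-k\), we find that all derivatives of order \(j-k\) of the polynomial
\(\sigma_x\) vanish at \(\xi\). Equivalently, \(\partial_\xi^k\sigma_x=0\).

The map \(\partial_\xi^k:\Sym^jT_x^*M\to\Sym^{j-k}T_x^*M\) is surjective. Hence
we may take \(c_j=d_j\) for \(j<k\) and \(c_j=d_j-d_{j-k}\) for
\(k\leq j<2k\). Then
\[
        c_0+\dots+c_{2k-1}=\ell_{2k}-\ell_k\leq(1-2^{-n})\ell_{2k}.
\]
By Lemma~\ref{lem:jets}, applied at a single free point, we may take
\(\rho=\ell_{2k}\). This again contradicts \eqref{eq:count}.
\end{proof}

\section{An adiabatic Hodge--Riemann inequality}
\label{sec:adiabatic}

We now prove Theorem~\ref{thm:adiabatic}, and we adopt its notation. Fix
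\(t\geq1\) and put
\[
        \Theta:=\Omega+t\beta .
\]
This is a K\"ahler form uniformly equivalent to \(\Omega\). In this section all
norms and harmonic representatives refer to \(\Theta\), and
\(dV=\Theta^N/N!\). The letter \(C\) denotes constants depending only on \(N\).
Since \(0\leq\Omega\leq\Theta\) and \(0\leq t\beta\leq\Theta\), we have the
pointwise bounds
\begin{equation}
\label{eq:pointwise-bounds}
        |\Omega|\leq C,\qquad|\beta|\leq C/t .
\end{equation}

\subsection{The adiabatic defect}

The squared norm of \(\widehat e\) is at most of order \(t^m\). The key point
is that multiplication by \(\Omega^{n-1}\) gains one power of \(t\).

\begin{lemma}
\label{lem:defect}
The harmonic representative \(\widehat e\) satisfies
\[
        \|\widehat e\|^2\leq CQt^m,
        \qquad
        \|\widehat e\wedge\Omega^{n-1}\|^2\leq CQt^{m-1}.
\]
\end{lemma}

\begin{proof}
By \ref{H2}, the form \(\widehat e\) is real of type \((1,1)\), and
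\(\Lambda\widehat e\) is an \(L^2\)-harmonic function. Hence
\(\Lambda\widehat e=0\) by \ref{H5}.

The form \(\beta\) has rank at most \(m\). At a given point we can therefore
choose coordinates such that, with \(\vartheta_a=i\,dz_a\wedge d\bar z_a\),
\[
        \Theta=\sum_{a=1}^N\vartheta_a,
        \qquad
        t\beta=\sum_{a=1}^m\lambda_a\vartheta_a,
        \qquad 0\leq\lambda_a\leq1 .
\]
Write \(\widehat e=i\sum h_{ab}\,dz_a\wedge d\bar z_b\), where \(h\) is a
trace-free Hermitian matrix. Put \(|h|^2=\sum_{a,b}|h_{ab}|^2\), and let
\(|h_a|^2=\sum_b|h_{ab}|^2\) be the squared length of the \(a\)-th row. Then
\begin{equation}
\label{eq:square}
        \widehat e^{\,2}\wedge\frac{\Theta^{N-2}}{(N-2)!}
        =\bigl((\tr h)^2-|h|^2\bigr)dV=-|h|^2\,dV .
\end{equation}
Deleting the \(a\)-th row and column of \(h\) gives a matrix with trace
\(-h_{aa}\) and squared norm \(|h|^2-2|h_a|^2+h_{aa}^2\). The first equality in
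\eqref{eq:square}, applied to this matrix in \(N-1\) variables, yields
\begin{equation}
\label{eq:mixed-square}
        \widehat e^{\,2}\wedge\vartheta_a\wedge\frac{\Theta^{N-3}}{(N-3)!}
        =-\bigl(|h|^2-2|h_a|^2\bigr)dV .
\end{equation}

Consider the polynomial
\[
        q(s):=-\frac1{(N-2)!}\int_Ye^2\wedge(\Omega+s\beta)^{N-2}
        =\sum_{j=0}^mq_js^j .
\]
Its coefficients satisfy \(|q_j|\leq CQ\). By \ref{H3} we may replace \(e\) by
\(\widehat e\) in each coefficient. Thus \eqref{eq:square} and
\eqref{eq:mixed-square} give
\[
        q(t)=\int_Y|h|^2\,dV,
        \qquad
        tq'(t)=\int_Y\sum_{a=1}^m\lambda_a\bigl(|h|^2-2|h_a|^2\bigr)dV .
\]
The first identity proves the bound for \(\|\widehat e\|^2\).

Define the adiabatic defect
\[
        \mathcal E:=\sum_{a=1}^m
        \Bigl((1-\lambda_a)|h|^2+2\lambda_a|h_a|^2\Bigr)\geq0 .
\]
The term of degree \(m\) cancels in \(mq(t)-tq'(t)\), so
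\begin{equation}
\label{eq:defect}
        \int_Y\mathcal E\,dV=mq(t)-tq'(t)
        =\sum_{j=0}^{m-1}(m-j)q_jt^j\leq CQt^{m-1}.
\end{equation}
For \(a\leq m\), the inequalities \(0\leq\lambda_a\leq1\) and
\(|h_a|\leq|h|\) imply
\begin{equation}
\label{eq:defect-controls}
        (1-\lambda_a)^2|h|^2\leq\mathcal E,
        \qquad
        |h_a|^2\leq\mathcal E .
\end{equation}

Set \(\Theta'=\sum_{a>m}\vartheta_a\), so that
\(\Omega=\Theta'+\sum_{a\leq m}(1-\lambda_a)\vartheta_a\). Let \(e'\) be the
part of \(\widehat e\) in which both indices exceed \(m\). By
\eqref{eq:defect-controls},
\[
        \bigl|\widehat e\wedge\Omega^{n-1}-e'\wedge(\Theta')^{n-1}\bigr|
        \leq C\mathcal E^{1/2}.
\]
The forms \(e'\) and \(\Theta'\) involve only the last \(n\) variables. Hence
\[
        e'\wedge(\Theta')^{n-1}
        =(n-1)!\Bigl(\sum_{a>m}h_{aa}\Bigr)
        \vartheta_{m+1}\wedge\dots\wedge\vartheta_N .
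\]
Since \(\sum_{a>m}h_{aa}=-\sum_{a\leq m}h_{aa}\), this form is also bounded by
\(C\mathcal E^{1/2}\). Therefore
\(|\widehat e\wedge\Omega^{n-1}|^2\leq C\mathcal E\), and \eqref{eq:defect}
completes the proof.
\end{proof}

\subsection{Almost primitive classes}

\begin{lemma}
\label{lem:almost-primitive}
The harmonic representative \(\widehat u\) satisfies
\[
        \|\widehat u\|^2\leq C\bigl(\varepsilon+Qt^{-m}\bigr).
\]
\end{lemma}

\begin{proof}
Since \(u\wedge\beta=0\), we have \(u\wedge\Theta^j=u\wedge\Omega^j\) for every
\(j\). By \eqref{eq:adiabatic-hypothesis} and \ref{H3}, the harmonic form
\(\widehat u\wedge\Theta^{r+1}\) lies in the class of
\(-\beta^m\wedge\widehat e\wedge\Omega^r\). Using \ref{H1},
\eqref{eq:pointwise-bounds} and Lemma~\ref{lem:defect}, we obtain
\begin{equation}
\label{eq:nonprimitive}
        \|\widehat u\wedge\Theta^{r+1}\|^2
        \leq Ct^{-2m}\|\widehat e\|^2\leq CQt^{-m}.
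\end{equation}

The form \(\widehat u\) has type \((m,m)\), and \(r=N-2m\). The pointwise
Lefschetz decomposition gives \(\widehat u=u_0+\Theta\wedge w\), where \(u_0\)
has type \((m,m)\) and \(u_0\wedge\Theta^{r+1}=0\). Multiplication by
\(\Theta^{r+2}\) is a pointwise isomorphism on forms of degree \(2m-2\), so
\(|w|\leq C|\widehat u\wedge\Theta^{r+1}|\). The pointwise Hodge--Riemann
relations give
\[
        \widehat u\wedge\overline{\widehat u}\wedge\Theta^r
        =(-1)^mr!\,|u_0|^2\,dV+w\wedge\bar w\wedge\Theta^{r+2}.
\]
By \ref{H3}, the integral of the left-hand side has absolute value
\(\varepsilon\). Hence \(\|u_0\|^2\leq\varepsilon+C\|w\|^2\), and the lemma
follows from \eqref{eq:nonprimitive}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adiabatic}]
By \ref{H3}, the Cauchy--Schwarz inequality, and
Lemmas~\ref{lem:defect} and~\ref{lem:almost-primitive},
\begin{align*}
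        \Bigl|\int_Yu\wedge e\wedge\Omega^{n-1}\Bigr|^2
        &=\Bigl|\int_Y\widehat u\wedge\widehat e\wedge\Omega^{n-1}\Bigr|^2
        \leq C\|\widehat u\|^2\,\|\widehat e\wedge\Omega^{n-1}\|^2\\
        &\leq C\bigl(\varepsilon+Qt^{-m}\bigr)\,Qt^{m-1}.
\end{align*}
This is \eqref{eq:adiabatic}.
\end{proof}

\section{Vanishing theorems}
\label{sec:vanishing}

We return to the setting of Section~\ref{sec:diagonal}, with \(A\) and \(M_k\)
as in Theorem~\ref{thm:base-locus}. Fix \(1\leq m<n\), and put \(r=n-m\) and
\(N=m+n\). Let \(S\subset M\) be the intersection of \(r\) very general members
of \(|L|\). Then \(S\) is smooth and connected of dimension \(m\), and it is
contained in none of the sets \(M_k\). Put
\[
        V:=\pr_1^{-1}(S)\subset W,
        \qquad
        \Sigma:=\Delta\cap V\cong S .
\]
The manifold \(V\) is a connected infinite cover of \(S\times M\), of dimension
\(N\). A holomorphic map \(f:Z\to V\) from a compact connected complex manifold
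is called vertical if \(\pr_1(f(Z))\neq S\). In that case \(\pr_1\circ f\) has
rank less than \(m\) everywhere, so \(f^*\omega_1^m=0\).

\begin{theorem}
\label{thm:period}
Let \(u\) be a smooth closed \(L^2\)-form of type \((m,m)\) on \(V\). Assume
that
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(u\wedge\omega_1=0\) and \(u\wedge\omega_2^{r+1}=0\);
\item \(f^*u=0\) for every vertical map \(f\).
\end{enumerate}
Then \(\int_\Sigma u=0\).
\end{theorem}

For each \(k\geq1\) we construct a modification of \(V\) to which
Theorem~\ref{thm:adiabatic} applies. The objects in the next two subsections
depend on \(k\), although the notation does not show it.

\subsection{Resolving the base locus}
\label{subsec:resolution}

Let \(V_1\subset W_1\) be the preimage of \(S\). It is the blow-up of \(V\)
along \(\Sigma\), and we keep the name \(E_1\) for its exceptional divisor. Let
\(\mathfrak c\) be the ideal generated by \(\mathfrak c(Ak,k)\) on \(V_1\). Its
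zero set is compact and lies over the proper subset \(S\cap M_k\) of \(S\).

We apply Hironaka's principalization theorem, in its analytic form
\cite{BierstoneMilman}, near this compact set. It provides a finite sequence of
blow-ups \(Y\to V_1\), with smooth compact centers over the zero set of
\(\mathfrak c\), after which both \(\mathfrak c\) and
\(\mathfrak c+\cO(-kE_1)\) are invertible. We may also arrange that their
divisors, the exceptional divisors and the transform of \(E_1\) together have
simple normal crossings. Let \(\mathcal G\) be the set of components of this
normal crossing divisor. Its members are smooth and compact. One of them is the
strict transform \(E_0\) of \(E_1\), which maps onto \(\Sigma\). All the others
are vertical.

Let \(E\) be the total transform of \(E_1\). Define effective \(\Q\)-divisors
\(F\) and \(F'\) by
\[
        \mathfrak c\cdot\cO_Y=\cO(-kF),
        \qquad
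        F':=\min(E,F),
\]
where the minimum is taken componentwise. Both \(F\) and \(F'\) are vertical,
and \(E_0\) has coefficient one in \(E\). Since \(\cO(-kF)+\cO(-kE)\) is
invertible, at each point one of the two local equations divides the other.
Hence
\begin{equation}
\label{eq:disjoint}
        \operatorname{supp}(E-F')\cap\operatorname{supp}(F-F')=\emptyset .
\end{equation}

Put
\[
        P_0:=A\omega_1+k^{-1}\omega_2,
        \qquad
        P:=P_0-\theta_{E+F}.
\]

\begin{lemma}
\label{lem:semipositive}
There is a smooth function \(\phi\) on \(Y\) such that \(P+dd^c\phi\geq0\).
Outside a compact set, the first and second derivatives of \(\phi\) are bounded
with respect to \(\omega_1+\omega_2\).
\end{lemma}

\begin{proof}
Let \((s_j)\) be an orthonormal basis of \(\cS(Ak,k)\). Pull back its Bergman
function \(B\) to \(Y\), and set
\[
        \phi:=k^{-1}\log B-\log|s_{E+F}|^2 .
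\]
In local frames, \(\mathbf s=(s_j)\) is a holomorphic map to \(\ell^2\). Let
\(g\) be a local equation of \(k(E+F)\). By the definition of \(F\), the
quotient \(\mathbf s/g\) is holomorphic and has no zeros. Thus \(\phi\) is
smooth, and
\[
        P+dd^c\phi=k^{-1}dd^c\log\|\mathbf s/g\|_{\ell^2}^2\geq0 .
\]
Outside a compact set we have \(\phi=k^{-1}\log B\). The bounds follow from
Theorem~\ref{thm:base-locus}(i), since the derivatives of \(B\) are bounded.
\end{proof}

\subsection{Uniform intersection numbers}

We have no bound for \(F\) that is uniform in \(k\). The truncated divisor
\(E-F'\) avoids this difficulty, because it meets only the part of \(F\) which
is dominated by \(E\).

\begin{lemma}
\label{lem:intersection}
There is a constant \(Q_0\), independent of \(k\), such that
\[
        \Bigl|\int_Y\theta_{E-F'}^2\wedge\omega_1^j\wedge P^{N-2-j}\Bigr|
        \leq Q_0
        \qquad\text{for }0\leq j\leq m .
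\]
\end{lemma}

\begin{proof}
Put \(P_1:=P_0-\theta_{E+F'}\) and \(P_2:=P_0-2\theta_E\). Then
\begin{equation}
\label{eq:P1}
        P_1=P+\theta_{F-F'}=P_2+\theta_{E-F'}.
\end{equation}
By \eqref{eq:disjoint}, the form \(\theta_{F-F'}\) is exact on the components
of \(E-F'\). We may therefore replace \(P\) by \(P_1\) in the integral.

The components of \(E\) are projective, since they lie over \(\Sigma\) in an
iterated blow-up. We claim that the rational classes \(\omega_1\), \(P_0\),
\(P_1\) and \(P_2\) are nef on each of them. The first two are semipositive.
The conormal bundle of \(\Sigma\) in \(V\) is \(T_M^*|_S\), and
\(T^*_M\otimes L\) is globally generated. Hence \(L\otimes\cO(-E_1)\) is
globally generated on \(E_1\). Since \(A\geq2\), this shows that \(P_2\) is
nef. The class \(P\) is nef by Lemma~\ref{lem:semipositive}. Finally, by
\eqref{eq:disjoint}, no curve lies in both of the effective divisors \(F-F'\)
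and \(E-F'\). One of the two expressions in \eqref{eq:P1} thus shows that
\(P_1\) has nonnegative degree on any irreducible curve in
\(\operatorname{supp}E\). This proves the claim.

Fix \(j\) and put \(d=N-j\). For a product
\(\Pi=P_{i_1}\wedge\dots\wedge P_{i_d}\) with indices in \(\{0,1,2\}\), define
\[
        I(\Pi):=\int_Y\omega_1^j\wedge(P_0^d-\Pi).
\]
The integrand has compact support. We have \(P_0-P_1=\theta_{E+F'}\) and
\(P_1-P_2=\theta_{E-F'}\), and both divisors are effective and supported in
\(\operatorname{supp}E\). Raising one index by one therefore adds to \(I\) an
intersection number of nef classes on an effective divisor. Such a number is
nonnegative \cite[Section~1.4]{Lazarsfeld}. It follows that
\[
        0\leq I(\Pi)\leq I(P_2^d)\qquad\text{for every }\Pi .
\]
The number \(I(P_2^d)\) can be computed on the fixed manifold \(V_1\). It is a
polynomial in \(k^{-1}\), so it is bounded independently of \(k\). Since
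\(\theta_{E-F'}=P_1-P_2\), the integral in the statement equals
\[
        -I(P_1^d)+2I(P_1^{d-1}\wedge P_2)-I(P_1^{d-2}\wedge P_2^2),
\]
which has absolute value at most \(2I(P_2^d)\).
\end{proof}

\subsection{The period on the diagonal}

\begin{proof}[Proof of Theorem~\ref{thm:period}]
Suppose that \(\int_\Sigma u\neq0\). After multiplying \(u\) by a constant, we
may assume that
\begin{equation}
\label{eq:normalization}
        \int_\Sigma u=\int_\Sigma\omega_1^m .
\end{equation}
Fix \(k\geq1\), let \(Y\) be as in Subsection~\ref{subsec:resolution}, and pull
\(u\) back to \(Y\).

\smallskip
\emph{Step 1: the K\"ahler form.}
The manifold \(Y\) is obtained from \(V\) by blowing up compact submanifolds.
By the usual construction it carries a K\"ahler form
\[
        \omega_Y=\omega_1+\omega_2-\theta_R+dd^c\psi,
\]
where \(R\) is an effective \(\R\)-divisor with components in \(\mathcal G\)
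and \(\psi\in C_c^\infty(Y)\). For \(0<\kappa\leq k^{-1}\), put
\[
        \Omega:=P+dd^c\phi+\kappa\,\omega_Y .
\]
By Lemma~\ref{lem:semipositive}, this is a K\"ahler form which is uniformly
equivalent to \(\omega_1+\omega_2\) outside a compact set. It is thus complete
and has infinite volume. Moreover, \(\omega_1\) and \(\omega_2\) are bounded
and \(u\) is square integrable with respect to it. We can write
\begin{equation}
\label{eq:Omega}
        \Omega=(A+\kappa)\,\omega_1+b\,\omega_2-\theta_G+d\gamma,
        \qquad
        b=k^{-1}+\kappa,
        \quad
        G=E+F+\kappa R,
\end{equation}
where \(\gamma\) and \(d\gamma\) are bounded.

Let \(c\geq1\) be the coefficient of \(E_0\) in \(G\), and set
\[
        \beta:=\omega_1,
        \qquad
        e:=c\,\theta_{E-F'} .
\]
As \(\kappa\to0\), we have \(c\to1\), and the integrals defining the number
\(Q\) of Theorem~\ref{thm:adiabatic} converge to those in
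Lemma~\ref{lem:intersection}. We fix \(\kappa\) so small that
\begin{equation}
\label{eq:Q}
        Q\leq Q_0+1 .
\end{equation}

\smallskip
\emph{Step 2: cohomological identities.}
On every vertical member of \(\mathcal G\), both \(u\) and \(\omega_1^m\)
restrict to zero. On \(E_0\), the forms \(u-\omega_1^m\) and
\(u\wedge\omega_2\) are pulled back from \(\Sigma\). There the first is exact
by \eqref{eq:normalization}, and the second vanishes for degree reasons.
Furthermore, the divisor \(G-c(E-F')\) is vertical. By
Subsection~\ref{subsec:divisors}, we conclude that
\begin{equation}
\label{eq:gysin}
        [u\wedge\theta_G]=[u\wedge e]=[\omega_1^m\wedge e],
        \qquad
        [u\wedge\omega_2\wedge\theta_G]=0 .
\end{equation}
We now multiply by \eqref{eq:Omega}, using \ref{H4} and \(u\wedge\omega_1=0\).
This gives
\[
        [u\wedge\Omega]=b\,[u\wedge\omega_2]-[\omega_1^m\wedge e],
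        \qquad
        [u\wedge\omega_2^j\wedge\Omega]=b\,[u\wedge\omega_2^{j+1}]
        \quad(j\geq1).
\]
By induction,
\begin{equation}
\label{eq:powers}
        [u\wedge\Omega^j]
        =b^j[u\wedge\omega_2^j]-[\omega_1^m\wedge e\wedge\Omega^{j-1}]
        \qquad(j\geq1).
\end{equation}
For \(j=r+1\) the first term on the right vanishes, so the hypothesis
\eqref{eq:adiabatic-hypothesis} holds. For \(j=r\), we pair \eqref{eq:powers}
with \(\bar u\). Since \(\bar u\wedge\omega_1=0\) and \(m\geq1\), we obtain
\begin{equation}
\label{eq:epsilon}
        \varepsilon=b^r\varepsilon_0\leq(2/k)^r\varepsilon_0,
        \qquad
        \varepsilon_0:=\Bigl|\int_Vu\wedge\bar u\wedge\omega_2^r\Bigr| .
\end{equation}
The number \(\varepsilon_0\) does not depend on \(k\).

\smallskip
\emph{Step 3: the contradiction.}
Over a point of \(S\setminus M_k\), the fiber of \(E_0\) is \(\PP^{n-1}\), and
\(\Omega\) restricts on it to \(c\) times the hyperplane class. By
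\eqref{eq:gysin},
\[
        \int_Yu\wedge e\wedge\Omega^{n-1}
        =c\int_{E_0}\omega_1^m\wedge\Omega^{n-1}
        =c^n\int_S\omega^m\geq1 .
\]
Here we used that the identities \eqref{eq:gysin} already hold in compactly
supported cohomology. Theorem~\ref{thm:adiabatic}, together with \eqref{eq:Q}
and \eqref{eq:epsilon}, now gives
\[
        1\leq C_N(Q_0+1)
        \Bigl(t^{m-1}(2/k)^r\varepsilon_0+\frac{Q_0+1}{t}\Bigr)
\]
for all \(k\geq1\) and \(t\geq1\). Since \(r\geq1\), letting first
\(k\to\infty\) and then \(t\to\infty\) yields a contradiction.
\end{proof}

\subsection{Proofs of the main results}
\label{subsec:main-proofs}

It remains to produce a nonzero period from harmonic forms of low degree. Put
\(\widetilde S:=\pi^{-1}(S)\), so that \(V=(\widetilde S\times X)/\Gamma\). The
manifold \(\widetilde S\) is connected by the Lefschetz hyperplane theorem.
Forms on \(V\) are graded by their degree in the first variable.

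\begin{lemma}
\label{lem:kernel}
Suppose that \(X\) carries a nonzero primitive \(L^2\)-harmonic form of type
\((p,q)\), where \(p+q=m\). Then there is a smooth closed \(L^2\)-form \(w\) of
type \((m,m)\) on \(V\), of type \((q,p)\) in the first variable, such that
\[
        w\wedge\omega_2^{r+1}=0,
        \qquad
        \int_\Sigma w\neq0 .
\]
\end{lemma}

\begin{proof}
The primitive forms make up a closed \(\Gamma\)-invariant subspace of
\(\cH^{p,q}_{(2)}(X)\). Let \((\alpha_j)\) be an orthonormal basis of this
subspace. By elliptic estimates, the series
\[
        \sum_j\overline{\alpha_j(x)}\wedge\alpha_j(y)
\]
converges locally smoothly on \(X\times X\), and \(\sum_j|\alpha_j|^2\) is
bounded. The sum does not depend on the basis, so it is invariant under the
diagonal action of \(\Gamma\). It therefore defines a closed \((m,m)\)-form on
\(W\). Let \(w\) be its restriction to \(V\).

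For fixed \(x\), the integral of \(|w(x,y)|^2\) over \(y\in X\) is at most a
constant times \(\sum_j|\alpha_j(x)|^2\). Since \(S\) is compact, \(w\) is
square integrable. The primitivity of the \(\alpha_j\) gives
\(w\wedge\omega_2^{r+1}=0\).

The closed form \(T=\sum_j\bar\alpha_j\wedge\alpha_j\) descends to \(M\), and
\(S\) is Poincar\'e dual to \(\omega^r\). By the pointwise Hodge--Riemann
relations, there is a constant \(c_{p,q}\neq0\) such that
\[
        \int_\Sigma w=\int_ST=\int_MT\wedge\omega^r
        =c_{p,q}\int_M\sum_j|\alpha_j|^2\,\omega^n\neq0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kollar}]
The cover \(X\) has infinite volume, so \(\cH^{0,0}_{(2)}(X)=0\). Suppose that
\(\cH^{m,0}_{(2)}(X)\neq0\) for some \(1\leq m<n\). Forms of type \((m,0)\) are
primitive, so Lemma~\ref{lem:kernel} provides a form \(w\) of type \((0,m)\) in
the first variable.

In local coordinates \(x_1,\dots,x_m\) on \(S\), the form \(w\) is divisible by
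\(d\bar x_1\wedge\dots\wedge d\bar x_m\). Hence \(w\wedge\omega_1=0\). For the
same reason \(f^*w=0\) for every vertical map \(f\), since \(\pr_1\circ f\) has
rank less than \(m\). Theorem~\ref{thm:period} gives \(\int_\Sigma w=0\), which
contradicts Lemma~\ref{lem:kernel}.

Thus \(\cH^{p,0}_{(2)}(X)=0\) for all \(p<n\). By Serre duality,
\eqref{eq:atiyah} and conjugation,
\[
        \chi(M,K_M)=(-1)^n\chi(M,\cO_M)
        =\sum_{q=0}^n(-1)^{n-q}\dim_\Gamma\cH^{q,0}_{(2)}(X)
        =\dim_\Gamma\cH^{n,0}_{(2)}(X).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
We argue by induction on \(n\). The Hodge star reduces the vanishing to degrees
less than \(n\). Degree zero is covered by \ref{H5}, and this settles the case
\(n=1\).

Suppose that the vanishing fails in dimension \(n\). By the type and Lefschetz
decompositions, \(X\) carries a nonzero primitive \(L^2\)-harmonic form of pure
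type and of some degree \(m\) with \(1\leq m<n\). Let \(w\) be the form of
Lemma~\ref{lem:kernel}, and let \(u\) be its harmonic representative on
\((V,\omega_1+\omega_2)\). Then \(u\) has type \((m,m)\). On closed forms,
integration over \(\Sigma\) is the pairing with a compactly supported Thom
form. Hence \ref{H3} gives
\[
        \int_\Sigma u=\int_\Sigma w\neq0 .
\]
We check that \(u\) satisfies the hypotheses of Theorem~\ref{thm:period}.

The manifold \(V\) is locally a K\"ahler product. Its Laplacian therefore
preserves the degree in the first variable and commutes with multiplication by
\(\omega_1\) and by \(\omega_2\). Thus \(u\) has degree \(m\) in the first
variable. The form \(u\wedge\omega_2^{r+1}\) is harmonic and lies in the class
of \(w\wedge\omega_2^{r+1}=0\), so it vanishes.

The form \(u\wedge\omega_1\) is \(L^2\)-harmonic and has degree \(m+2\) in the
first variable. It is closed and coclosed. Comparing degrees, we see that it is
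closed and coclosed in the first variable separately. By Fubini's theorem, its
coefficients along almost every fiber of \(\pr_2:V\to M\) are
\(L^2\)-harmonic \((m+2)\)-forms on \(\widetilde S\). But
\(\widetilde S\to S\) is a large Galois cover of dimension \(m<n\). The
induction hypothesis therefore gives \(u\wedge\omega_1=0\).

Finally, let \(f:Z\to V\) be vertical. The compact analytic set \(f(Z)\) meets
every fiber of \(\pr_1\) in a finite set, because \(X\) is large. Hence
\(\dim f(Z)<m\), and so \(f^*u=0\).

Theorem~\ref{thm:period} now gives \(\int_\Sigma u=0\), a contradiction. This
proves the vanishing. By \eqref{eq:atiyah},
\[
        (-1)^{n-p}\chi(M,\Omega_M^p)=\dim_\Gamma\cH^{p,n-p}_{(2)}(X)\geq0 .
\]
Summing over \(p\) gives \((-1)^n\chi(M)\geq0\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:shafarevich}]
Let \(\alpha\neq0\) be an \(L^2\) holomorphic \(p\)-form on \(X\), and suppose
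that \(d:=\dim\operatorname{Sh}_X(M)>p\). Embed \(M\) in a projective space,
and let \(M'\subset M\) be a very general linear section of dimension \(d\).
Then \(M'\) is smooth, and \(X':=\pi^{-1}(M')\) is connected. The Shafarevich
map is generically finite on \(M'\), and its defining property holds at very
general points of \(M'\). Hence \(X'\to M'\) is generically large.

The restriction \(\alpha|_{X'}\) is nonzero for a nonempty open set of linear
sections in the classical topology, so we may assume this as well. It is square
integrable by the mean value inequality. Since \(p<\dim M'\), this contradicts
Theorem~\ref{thm:kollar}.
\end{proof}

\end{document}
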